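# The Grothendieck Constant is the Threshold of NP-Hardness, Even When the Relaxation is Exact

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-hard to distinguish matrices on which Grothendieck's semidefinite relaxation is exact from matrices on which it loses a factor $K_G-\varepsilon$. Raghavendra and Steurer obtained this threshold from the Unique Games Conjecture, for relaxations that are only nearly exact. Our reduction starts directly from 3SAT.

## 1 Introduction

For a real matrix $A=(a_{ij})$, put
$$
\mathrm{OPT}(A)=\max_{f_i,g_j\in\{\pm1\}}\sum_{i,j}a_{ij}f_ig_j,\qquad
\mathrm{SDP}(A)=\sup_{\|u_i\|=\|v_j\|=1}\sum_{i,j}a_{ij}\langle u_i,v_j\rangle .
$$
Grothendieck's inequality [Gro53] says that
$$
\mathrm{OPT}(A)\le \mathrm{SDP}(A)\le K\cdot \mathrm{OPT}(A)
$$
for a universal $K$. The least such $K$ is the Grothendieck constant $K_G$. Since $\mathrm{SDP}(A)$ can be computed efficiently to any accuracy, $\mathrm{OPT}(A)$ and the cut norm can be approximated within essentially this factor [AN06].

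Much work has gone into the value of $K_G$. Krivine [Kri77] proved $K_G\le\pi/(2\log(1+\sqrt2))$, and Braverman, Makarychev, Makarychev and Naor [BMMN13] showed that this inequality is strict. Li et al. [LSX+26] and Heilman [Hei26] made the improvement explicit. Following [SLX+26], Heilman, Jones and Malavolta [HJM26] proved $1.773\le K_G\le1.7799$. The upper bounds all come from Krivine rounding schemes, which are optimal ways to round this particular relaxation [NR14].

It is natural to ask whether some other algorithm can do better than $K_G$. Direct reductions have given NP-hardness within $\pi/2-\varepsilon$ [BRS17], and then within $\pi/2+\varepsilon_0$ for a small $\varepsilon_0>0$ [BLT22]. Starting from Unique Games [Kho02], Khot and O'Donnell [KO09] reached the Davie–Reeds constant $1.676\ldots$, and Raghavendra and Steurer [RS09] reached $K_G$ itself. Satisfiable unique games are easy, so these last two reductions must start from instances with errors. They do not address matrices with $\mathrm{OPT}(A)=\mathrm{SDP}(A)$.

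We prove the optimal hardness result under this exact promise.

**Theorem 1.1 (Main).** *For every $\varepsilon>0$, a polynomial-time algorithm maps each instance of 3SAT to a symmetric rational matrix $A$ with $\mathrm{SDP}(A)=1$, such that:*

1. *if the instance is satisfiable, then $\mathrm{OPT}(A)=1$;*
2. *if it is not, then $\mathrm{OPT}(A)\le 1/K_G+\varepsilon$.*

The ratio $\mathrm{SDP}(A)/\mathrm{OPT}(A)$ always lies in $[1,K_G]$, and the theorem says that the two ends of this interval cannot be told apart unless P = NP. By Tsirelson's theorem [Tsi87], it is therefore NP-hard to distinguish XOR games with no quantum advantage from games with almost the largest possible advantage. The factor $K_G-\varepsilon$ also applies to the cut norm, since the cut norm of $\left(\begin{smallmatrix}A&-A\\-A&A\end{smallmatrix}\right)$ equals $\mathrm{OPT}(A)$.

Given hardness of Unique Games, [RS09] yields the corresponding statement with $1-\varepsilon$ in item 1. The new features here are the exact promise and the route to it: the only complexity-theoretic inputs are gap hardness of 3SAT and parallel repetition. We do not determine the value of $K_G$.

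Our main idea is to decode with a linear map that has entries of both signs. The map takes a bounded function on hashed copies of a long code to a Gaussian polynomial. It does not preserve boundedness. We show that, after averaging over many hash sizes, its output either has an influential coordinate or is close to the low-degree part of a bounded function.

**Sum-of-squares.** The reduction also gives an unconditional lower bound for the strongest standard hierarchy of relaxations.

**Theorem 1.2.** *For every $\varepsilon>0$ there are $c>0$ and $N\times N$ matrices $A$, for arbitrarily large $N$, such that $\mathrm{OPT}(A)\le1/K_G+\varepsilon$ while the sum-of-squares relaxation of degree $N^c$ has value exactly $1$.*

The sections are arranged as follows.

1. Section 2 recalls Hermite projection games.
2. Section 3 sets up kernels and their Gaussian polynomials.
3. Section 4 constructs and analyzes the decoding map.
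4. Section 5 proves Theorem 1.1, and Section 6 proves Theorem 1.2.

## 2 Hermite Projection Games

For a function $f$ on Gaussian space, let $f_m$ be its Hermite component of degree $m$.

**Definition 2.1.** A *game* is a real sequence $q=(q_m)_{m\ge1}$ with $q_1=1$ and $|q_m|\le1$. Its *value* is
$$
v(q)=\sup_{d\ge1}\ \sup_{f,g:\mathbb R^d\to[-1,1]}\ \sum_{m\ge1}q_m\,\mathbb E[f_mg_m].
$$
It has *degree at most $D$* if $q_m=0$ for $m>D$.

We use the following result of [RS09], in the form given in [HJM26, Theorem 2.2].

**Theorem 2.2.** *There is a game $q$ with $v(q)=1/K_G$.*

**Corollary 2.3.** *For every $\varepsilon>0$ there is a game of finite degree, with rational coefficients, whose value is at most $1/K_G+\varepsilon$.*

*Proof.* Take $q$ from Theorem 2.2 and $0<\rho<1$. The Ornstein–Uhlenbeck operator $f\mapsto\sum_m\rho^mf_m$ preserves the bound $|f|\le1$. Hence the game $(\rho^{m-1}q_m)$ has value at most $1/(\rho K_G)$.

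Since $\sum_m|\mathbb E f_mg_m|\le1$, changing each coefficient by at most $\eta$ changes the value by at most $\eta$. Take $\rho$ near $1$, truncate at a large degree, and round the coefficients. ∎

## 3 Preliminaries

Fix a degree $D$. Throughout, $C$ denotes a constant depending only on $D$, and its value may change between occurrences.

Let $\Gamma=\mathbb F_2^\ell$ and $\chi_S(\sigma)=(-1)^{\langle S,\sigma\rangle}$. We call $S\in\Gamma$ a *frequency* and $\sigma\in\Gamma$ a *label*. Averages over finite sets are uniform unless stated otherwise.

**Definition 3.1 (Kernels).** A *kernel* on $\Gamma$ is a tuple $\varphi=(\varphi_1,\dots,\varphi_D)$ of symmetric functions $\varphi_m:\Gamma^m\to\mathbb R$. We put
$$
\langle\varphi,\eta\rangle=\sum_m\mathbb E[\varphi_m\eta_m],\qquad
\|\varphi\|_1=\sum_m\mathbb E|\varphi_m|,\qquad
\|\varphi\|_\infty=\max_m\max|\varphi_m|,
$$
and $\|\varphi\|^2=\langle\varphi,\varphi\rangle$. Its Fourier coefficients and influences are
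$$
\widehat\varphi_m(\sigma_1,\dots,\sigma_m)=\mathbb E_{S_1,\dots,S_m}\Big[\varphi_m(S_1,\dots,S_m)\prod_i\chi_{S_i}(\sigma_i)\Big],
$$
$$
\mathrm{Inf}_\sigma(\varphi)=\sum_m\sum_{\sigma_2,\dots,\sigma_m}\widehat\varphi_m(\sigma,\sigma_2,\dots,\sigma_m)^2 .
$$

Parseval's identity gives $\sum_\sigma\mathrm{Inf}_\sigma(\varphi)=\|\varphi\|^2$. For a set of labels $\Sigma$, let $\Pi_\Sigma$ be the orthogonal projection that keeps exactly those Fourier coefficients whose indices all lie in $\Sigma$. It increases no influence.

The *slice* of $\varphi$ at $\sigma$ is the tuple $\psi$ given by
$$
\psi_m(S_2,\dots,S_m)=\mathbb E_{S_1}[\varphi_m(S_1,\dots,S_m)\chi_{S_1}(\sigma)].
$$
With norms defined as for kernels, $\|\psi\|^2=\mathrm{Inf}_\sigma(\varphi)$ and $\|\psi\|_\infty\le\|\varphi\|_\infty$.

For any tuple $\psi$ of this shape, let $\sigma*\psi$ be the kernel obtained by symmetrizing $\chi_{S_1}(\sigma)\psi_m(S_2,\dots,S_m)$. Then $\|\sigma*\psi\|_\infty\le\|\psi\|_\infty$. Moreover, $\langle\eta,\sigma*\psi\rangle$ is the inner product of $\psi$ with the slice of $\eta$ at $\sigma$. In particular,
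$$
|\langle\eta,\sigma*\psi\rangle|\le\mathrm{Inf}_\sigma(\eta)^{1/2}\,\|\psi\|. \tag{1}
$$

**Definition 3.2 (Polynomials of a kernel).** Let $(X_\sigma)_{\sigma\in\Gamma}$ be independent standard Gaussians, and let $h\in\{\pm1\}^\Gamma$ be uniform. Define
$$
I(\varphi)=\sum_m\frac1{\sqrt{m!}}\sum_{\sigma_1,\dots,\sigma_m}\widehat\varphi_m(\sigma_1,\dots,\sigma_m)\,{:}X_{\sigma_1}\cdots X_{\sigma_m}{:}\,,
$$
$$
P(\varphi)(h)=\sum_m\frac1{\sqrt{m!}}\sum_{\sigma_1,\dots,\sigma_m\ \mathrm{distinct}}\widehat\varphi_m(\sigma_1,\dots,\sigma_m)\,h(\sigma_1)\cdots h(\sigma_m).
$$
Here $:\ :$ is the Wick product, which replaces each power of a variable by the corresponding monic Hermite polynomial.

The map $I$ is an isometry onto the span of the Hermite polynomials of degrees $1,\dots,D$. The map $P$ is a contraction into $L^2$, and it is an isometry in degree one. Also,
$$
I(\Pi_\Sigma\varphi)=\mathbb E\big[I(\varphi)\mid X_\sigma,\ \sigma\in\Sigma\big]. \tag{2}
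$$

The variables $\xi_S=|\Gamma|^{-1}\sum_\sigma\chi_S(\sigma)X_\sigma$ are independent Gaussians of variance $1/|\Gamma|$. Wick products are multilinear, so
$$
I(\varphi)=\sum_m\frac1{\sqrt{m!}}\sum_{S_1,\dots,S_m}\varphi_m(S_1,\dots,S_m)\,{:}\xi_{S_1}\cdots\xi_{S_m}{:}\,. \tag{3}
$$

We use two standard facts (see [Jan97, MOO10]).

- **Hypercontractivity.** A polynomial $Y$ of degree at most $D$ in independent Gaussians and uniform signs satisfies $\|Y\|_p\le(p-1)^{D/2}\|Y\|_2$ for $p\ge2$.
- **The diagram formula.** The expectation of a product of Wick products is a sum over perfect matchings of their factors, with no pair inside a single Wick product. Each matching contributes the product of the covariances of its pairs.

For $0<\delta\le1$ we smooth the absolute value by $\Psi(u)=\sqrt{u^2+\delta^2}$. This convex function satisfies
$$
|u|\le\Psi(u)\le u\Psi'(u)+\delta,\qquad |\Psi'|\le1,\qquad |\Psi^{(r)}|\le c_r\delta^{1-r}\quad(r\ge2).
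$$

The next lemma is a version of the invariance principle of [MOO10]. Appendix A contains the proof.

**Lemma 3.3 (Invariance).** *For every kernel $\eta$,*
$$
\mathbb E\Psi(P(\eta))\le\mathbb E\Psi(I(\eta))+C\delta^{-2}\sum_y\mathrm{Inf}_y(\eta)^{3/2}.
$$

## 4 The Sampled Long Code

For $M=(S_0,\dots,S_k)\in\Gamma^{k+1}$, define the affine map
$$
S_M:\mathbb F_2^k\to\Gamma,\qquad S_M(a)=S_0+\sum_{i=1}^ka_iS_i .
$$
Write $N=2^k$. We will repeatedly use the following observation.

> **(A)** If $a_1,\dots,a_r$ are affinely independent and $M$ is uniform, then $S_M(a_1),\dots,S_M(a_r)$ are independent and uniform. Independent uniform points $a_1,\dots,a_r$ are affinely dependent with probability at most $2^r/N$.

**Definition 4.1 (Sampling).** The *sample* of a kernel $\varphi$ on $\Gamma$ is the kernel on $\mathbb F_2^k$ given by
$$
\varphi^M_m(a_1,\dots,a_m)=\varphi_m(S_M(a_1),\dots,S_M(a_m))\cdot\mathbf 1[a_1,\dots,a_m\text{ affinely independent}].
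$$
Fix *scales* $k_1<\dots<k_L$. Let $\Omega(\Gamma)$ be the probability space of triples $(j,M,h)$, where $j\in\{1,\dots,L\}$, $M\in\Gamma^{k_j+1}$ and $h:\mathbb F_2^{k_j}\to\{\pm1\}$ are chosen uniformly in turn. Define
$$
(J\varphi)(j,M,h)=P(\varphi^M)(h).
$$
The *decoding map* is the adjoint $J^*$, from $L^2(\Omega(\Gamma))$ to kernels.

The *codeword* of a label $\sigma$ is the sign function
$$
w_\sigma(j,M,h)=\chi_{S_0}(\sigma)\,h\big(\langle S_1,\sigma\rangle,\dots,\langle S_{k_j},\sigma\rangle\big).
$$
Let $e_\sigma$ be the degree-one kernel $S\mapsto\chi_S(\sigma)$, and put $\Lambda=2^{k_LD}$.

**Lemma 4.2 (Basic properties).**

1. *$J$ is a contraction, $Je_\sigma=w_\sigma$, and $J^*w_\sigma=e_\sigma$.*
2. *At scale $k$, we have $\mathbb E_{M,h}|P(\varphi^M)|\le N^D\|\varphi\|_1$.*
3. *We have $|J\varphi|\le D\Lambda\|\varphi\|_\infty$. If $|f|\le1$, then $\|J^*f\|_\infty\le\Lambda$.*

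*Proof.* By (A), $\mathbb E_M\|\varphi^M\|^2\le\|\varphi\|^2$, with equality in degree one. So $J$ is a contraction and is isometric in degree one. It sends different degrees to orthogonal functions, and therefore $J^*Je_\sigma=e_\sigma$.

The sample $e_\sigma^M$ has a single nonzero Fourier coefficient. This coefficient equals $\chi_{S_0}(\sigma)$ and sits at $(\langle S_i,\sigma\rangle)_{i=1}^k$. Hence $Je_\sigma=w_\sigma$.

For a kernel $\eta$ on $\mathbb F_2^k$ we have $|P(\eta)|\le N^D\|\eta\|_1$ pointwise, and (A) gives $\mathbb E_M\|\varphi^M\|_1\le\|\varphi\|_1$. This proves item 2 and the first bound in item 3. The second bound follows from item 2 by duality. ∎

Let $\mathcal K$ be the set of kernels $F$ such that $I(F)$ is the part of degrees $1,\dots,D$ of some measurable function $\mathbb R^\Gamma\to[-1,1]$. This is a compact convex subset of the unit ball, and
$$
\max_{F\in\mathcal K}\langle F,\varphi\rangle=\mathbb E|I(\varphi)|. \tag{4}
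$$

**Theorem 4.3 (Decoding).** *For every $D$ and $\varepsilon>0$ there are $\tau>0$ and scales $D\le k_1<\dots<k_L$ with the following property. Let $\Gamma=\mathbb F_2^\ell$ have any dimension, let $\Sigma\subseteq\Gamma$, and let $f:\Omega(\Gamma)\to[-1,1]$. If every influence of $F=\Pi_\Sigma J^*f$ is at most $\tau$, then $\mathrm{dist}(F,\mathcal K)\le\varepsilon$.*

**Proof Overview.** By duality, it is enough to show that $J$ does not increase the $L^1$ norm of a polynomial with small influences. There are two steps.

1. For bounded kernels, sampling nearly preserves the distribution of the polynomial. The sampled frequencies have many linear dependencies, but a Gaussian interpolation only ever examines $2D$ of them at once (Section 4.1).
2. A general kernel splits at each scale into small, intermediate and large values. Large values are too rare to be sampled. Intermediate values at different scales are disjoint, so they average out (Section 4.2).

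### 4.1 Bounded Kernels

**Lemma 4.4 (Sampling preserves distributions).** *If $\|\varphi\|_\infty\le T$ with $T\ge1$, then*
$$
\big|\mathbb E_M\mathbb E\Psi(I(\varphi^M))-\mathbb E\Psi(I(\varphi))\big|\le\frac{CT^2}{\delta\sqrt N}.
$$

*Proof.* Fix $M$. Let $\mathcal X$ be the disjoint union of $\mathbb F_2^k$ and $\Gamma$. Define $s:\mathcal X\to\Gamma$ to be $S_M$ on the first part and the identity on the second.

For $t\in[0,1]$, let $\nu_t$ be the probability measure that gives mass $t/N$ to each point of the first part and $(1-t)/|\Gamma|$ to each point of the second. Let $(\xi_x)_{x\in\mathcal X}$ be independent centered Gaussians with variances $\nu_t(x)$, and put
$$
Y_t=\sum_m\frac1{\sqrt{m!}}\sum_{x_1,\dots,x_m}\varphi_m(s(x_1),\dots,s(x_m))\,{:}\xi_{x_1}\cdots\xi_{x_m}{:}\,.
$$

By (3), $Y_0$ has the law of $I(\varphi)$. The variable $Y_1$ is the polynomial of the sample with the indicator of affine independence omitted. By (A), restoring that indicator changes it by at most $CT/\sqrt N$ in $L^2$.

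The derivative $\partial Y_t/\partial\xi_x$ depends on $x$ only through $s(x)$. It equals $Y_t^{s(x)}$, where
$$
Y_t^S=\sum_m\frac m{\sqrt{m!}}\sum_{x_2,\dots,x_m}\varphi_m(S,s(x_2),\dots,s(x_m))\,{:}\xi_{x_2}\cdots\xi_{x_m}{:}\,.
$$

Differentiating a Gaussian expectation in the variance of $\xi_x$ applies $\frac12\partial^2_{\xi_x}$ to the integrand. Differentiating a Wick polynomial in that variance applies $-\frac12\partial^2_{\xi_x}$ to the polynomial. The terms containing $\Psi'$ therefore cancel, and for $0<t<1$,
$$
\frac d{dt}\mathbb E\Psi(Y_t)=\frac12\mathbb E\big[\Psi''(Y_t)\Delta_t\big],\qquad
\Delta_t=\mathbb E_{a\in\mathbb F_2^k}\big(Y_t^{S_M(a)}\big)^2-\mathbb E_{S\in\Gamma}\big(Y_t^S\big)^2. \tag{5}
$$

By the diagram formula, there is a function $\Theta$, independent of $M$ and $t$, with $|\Theta|\le CT^4$ and
$$
\mathbb E\big[(Y_t^S)^2(Y_t^{S'})^2\big]=\mathbb E_{x_1,\dots,x_{2D-2}\sim\nu_t}\,\Theta\big(S,S',s(x_1),\dots,s(x_{2D-2})\big).
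$$
Expanding $\Delta_t^2$ and averaging over $M$ gives four expectations of $\Theta$, with signs $+,-,-,+$.

Each of these involves at most $2D$ independent uniform points of $\mathbb F_2^k$. When those points are affinely independent, all arguments of $\Theta$ are independent and uniform in $\Gamma$. So each expectation is within $CT^4/N$ of the uniform average of $\Theta$. It follows that $\mathbb E_M\mathbb E\Delta_t^2\le CT^4/N$.

Now integrate (5), using $|\Psi''|\le1/\delta$ and Cauchy–Schwarz. ∎

**Lemma 4.5 (Sampling preserves influences).** *If $\|\varphi\|_\infty\le T$, then*
$$
\mathbb E_M\sum_{y\in\mathbb F_2^k}\mathrm{Inf}_y(\varphi^M)^2\le\sum_{\sigma\in\Gamma}\mathrm{Inf}_\sigma(\varphi)^2+\frac{CT^4}N .
$$

*Proof.* For any kernel $\eta$, put
$$
Z_\eta(a,a')=\sum_m\mathbb E_{a_2,\dots,a_m}\big[\eta_m(a,a_2,\dots,a_m)\,\eta_m(a',a_2,\dots,a_m)\big].
$$
Then $\mathrm{Inf}_y(\eta)=\mathbb E_{a,a'}[Z_\eta(a,a')\chi_{a+a'}(y)]$. Orthogonality of characters gives
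$$
\sum_y\mathrm{Inf}_y(\eta)^2=\mathbb E_{a,a',b}\big[Z_\eta(a,a')\,Z_\eta(b,a+a'+b)\big]. \tag{6}
$$

For $\eta=\varphi^M$, the right side is an average over $2D+1$ independent points: $a$, $a'$, $b$, and $D-1$ further points for each factor.

Suppose these points are affinely independent. Then all indicators in Definition 4.1 equal $1$, and the images of the points under $S_M$ are independent and uniform. Since $S_M$ is affine,
$$
S_M(a+a'+b)=S_M(a)+S_M(a')+S_M(b).
$$
The average over $M$ is thus the right side of (6) for $\varphi$. By (A), the remaining choices of points cause an error of at most $CT^4/N$. ∎

### 4.2 Removing the Bound

We first show that the smoothed sign of a bounded kernel's polynomial barely correlates with kernels of small $L^1$ norm.

**Lemma 4.6.** *There is a constant $E(D,\delta,T)$ such that, whenever $\|\alpha\|_\infty\le T$,*
$$
\big|\mathbb E[\Psi'(I(\alpha))\,I(\eta)]\big|\le E(D,\delta,T)\,\|\eta\|_1\qquad\text{for every kernel }\eta.
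$$

*Proof.* Write $\partial_S=\partial/\partial\xi_S$. By (3) and Gaussian integration by parts, the expectation equals
$$
\sum_m\frac1{\sqrt{m!}}\,\mathbb E_{S_1,\dots,S_m}\Big[\eta_m(S_1,\dots,S_m)\cdot\mathbb E\,\partial_{S_1}\cdots\partial_{S_m}\Psi'(I(\alpha))\Big].
$$
Each derivative $\partial_{S_1}\cdots\partial_{S_r}I(\alpha)$, with $r\ge1$, is a polynomial of the form (3), possibly with a constant term, whose kernel is bounded by $CT$. Its $L^2$ norm is therefore at most $CT$.

The chain rule, Hölder's inequality and hypercontractivity now bound the inner expectation in terms of $D$, $\delta$ and $T$ alone. ∎

**Proposition 4.7 ($L^1$ comparison).** *For every $D$ and $\varepsilon>0$ there are $\tau_0>0$ and scales $D\le k_1<\dots<k_L$ such that the following holds for every $\Gamma$. If $\|\varphi\|\le1$ and all influences of $\varphi$ are at most $\tau_0$, then*
$$
\mathbb E|J\varphi|\le\mathbb E|I(\varphi)|+\varepsilon .
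$$

*Proof.* Let $\delta\in(0,1)$ be small, and put $\tau_0=\delta^{12}$ and $L=\lceil\delta^{-12}\rceil$.

Set $T_1=1$. Choose successively $k_1,T_2,k_2,\dots,k_L,T_{L+1}$, with both sequences increasing and $k_1\ge D$, so that $N_j=2^{k_j}$ satisfies
$$
\frac{T_j^4}{N_j}\le\delta^6,\qquad
\frac{T_j+N_j^D+E(D,\delta,T_j)}{T_{j+1}}\le\delta^6. \tag{7}
$$
These choices do not depend on $\Gamma$.

Fix $j$. Write $\varphi=\alpha_j+\beta_j+\gamma_j$, where the three kernels keep the values of $\varphi$ whose absolute value lies in $[0,T_j]$, $(T_j,T_{j+1}]$ and $(T_{j+1},\infty)$, respectively. Then
$$
\|\alpha_j\|\le1,\qquad \|\gamma_j\|_1\le\frac1{T_{j+1}},\qquad \sum_j\|\beta_j\|^2\le1 .
$$
In particular, $\mathbb E_j\|\beta_j\|\le L^{-1/2}\le\delta^6$.

*Discarding two of the parts.* At scale $k_j$, Lemma 4.2 and (7) give
$$
\mathbb E_{M,h}|P(\varphi^M)|\le\mathbb E_{M,h}|P(\alpha_j^M)|+\|\beta_j\|+\delta^6. \tag{8}
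$$

*Influences of the bounded part.* Let $\psi$ be the slice of $\alpha_j$ at a label $\sigma$. Then $\|\psi\|\le1$ and $\|\psi\|_\infty\le T_j$. By (1),
$$
\mathrm{Inf}_\sigma(\alpha_j)=\langle\varphi-\beta_j-\gamma_j,\ \sigma*\psi\rangle
\le\sqrt{\tau_0}+\|\beta_j\|+T_j\|\gamma_j\|_1\le2\delta^6+\|\beta_j\|.
$$
The influences of $\alpha_j$ sum to at most $1$, so the same bound holds for $\sum_\sigma\mathrm{Inf}_\sigma(\alpha_j)^2$.

Also $\mathbb E_M\sum_y\mathrm{Inf}_y(\alpha_j^M)\le1$. Lemma 4.5 and Cauchy–Schwarz therefore give
$$
\mathbb E_M\sum_y\mathrm{Inf}_y(\alpha_j^M)^{3/2}\le C\big(\delta^6+\|\beta_j\|\big)^{1/2}.
$$
Applying Lemma 3.3 and then Lemma 4.4, we obtain
$$
\mathbb E_{M,h}|P(\alpha_j^M)|\le\mathbb E\Psi(I(\alpha_j))+C\delta^2+C\delta^{-2}\big(\delta^6+\|\beta_j\|\big)^{1/2}. \tag{9}
$$

*Returning to $\varphi$.* We have $\Psi(u)\le u\Psi'(u)+\delta$ and $|\Psi'|\le1$. Lemma 4.6 and (7) give
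$$
\mathbb E\Psi(I(\alpha_j))\le\mathbb E\big[\Psi'(I(\alpha_j))\,I(\varphi-\beta_j-\gamma_j)\big]+\delta
\le\mathbb E|I(\varphi)|+\|\beta_j\|+\delta^6+\delta. \tag{10}
$$

Combine (8), (9) and (10), and average over $j$. By concavity of the square root, the total error is at most $C\delta$. Choose $\delta$ so that $C\delta\le\varepsilon$. ∎

*Proof of Theorem 4.3.* Apply Proposition 4.7 with $\varepsilon/2$, and put $\tau=\varepsilon^2\tau_0/(4D)$. By (4),
$$
\mathrm{dist}(F,\mathcal K)=\max_{\|\varphi\|\le1}\big(\langle F,\varphi\rangle-\mathbb E|I(\varphi)|\big).
$$

Given $\varphi$ with $\|\varphi\|\le1$, let $H$ be the set of labels whose influence on $\varphi$ exceeds $\tau_0$. Then $|H|\le1/\tau_0$.

Put $\varphi'=\Pi_{\Sigma\setminus H}\varphi$. Every influence of $\varphi'$ is at most $\tau_0$, and (2) gives $\mathbb E|I(\varphi')|\le\mathbb E|I(\varphi)|$. Moreover,
$$
\|F-\Pi_{\Sigma\setminus H}F\|^2\le D\sum_{\sigma\in H}\mathrm{Inf}_\sigma(F)\le\varepsilon^2/4 .
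$$
Since $\Pi_{\Sigma\setminus H}F=\Pi_{\Sigma\setminus H}J^*f$, we conclude that
$$
\langle F,\varphi\rangle\le\mathbb E[f\cdot J\varphi']+\frac\varepsilon2\le\mathbb E|J\varphi'|+\frac\varepsilon2\le\mathbb E|I(\varphi)|+\varepsilon . \qquad∎
$$

## 5 The Reduction

All formulas below are 3-CNF formulas with three distinct variables in each clause. Call such a formula *far from satisfiable* if every assignment satisfies at most $90\%$ of its clauses. Håstad [Hås01] gives a polynomial-time reduction from 3SAT that produces a satisfiable formula from a satisfiable instance, and a formula far from satisfiable otherwise.

Theorem 1.1 thus follows from Corollary 2.3 and the next statement.

**Theorem 5.1 (Hardness from a game).** *Let $q$ be a rational game of finite degree, and let $\varepsilon>0$. A polynomial-time algorithm maps each formula to a symmetric rational matrix $A$ with $\mathrm{SDP}(A)=1$. If the formula is satisfiable, then $\mathrm{OPT}(A)=1$. If it is far from satisfiable, then $\mathrm{OPT}(A)\le v(q)+4\varepsilon$.*

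### 5.1 The Matrix

Let $q$ have degree at most $D$, and take $\tau$ and the scales from Theorem 4.3. Let $Q$ be the operator on kernels that multiplies degree $m$ by $q_m$. Let $R$ be a large constant, chosen in Section 5.3.

A *question* is an ordered tuple $U=(c_1,\dots,c_R)$ of clauses. Its label space is $\Gamma_U=\mathbb F_2^{3R}$, with one coordinate for each variable in each position. Let $\Sigma_U\subseteq\Gamma_U$ be the set of labels that satisfy $c_i$ in position $i$ for every $i$.

View $M\in\Gamma_U^{k+1}$ as a matrix with $k+1$ rows and three columns in each position. Its *name* is the list of the following records, one for each position $i$:

- the clause $c_i$ and its three columns, if at least two of these columns are nonzero;
- the variable and its column, if exactly one column is nonzero;
- a blank, if all three columns are zero.

In the last two cases the name forgets the clause. This is the only link between different questions.

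A *point* is a triple $(j,\text{name of }M,h)$, where $(j,M,h)\in\Omega(\Gamma_U)$ for some $U$. A function $f$ on points induces a function $f_U$ on each $\Omega(\Gamma_U)$. Define
$$
F_U=\Pi_{\Sigma_U}J^*f_U,\qquad G_U=\Pi_{\Sigma_U}J^*g_U,\qquad B(f,g)=\mathbb E_U\langle F_U,QG_U\rangle .
$$
Let $A$ be the matrix of the symmetric bilinear form $B$, with rows and columns indexed by points.

There are polynomially many questions, and each contributes a matrix of constant size. The entries are rational, because each factor $1/\sqrt{m!}$ appears twice. So $A$ is computable in polynomial time.

### 5.2 Completeness

**Lemma 5.2.** *For every formula, $\mathrm{SDP}(A)=1$. If the formula is satisfiable, then $\mathrm{OPT}(A)=1$.*

*Proof.* The operators $J^*$, $\Pi_{\Sigma_U}$ and $Q$ are contractions, also on Hilbert-valued functions. Hence $\mathrm{SDP}(A)\le1$.

An assignment $z$ to the variables gives a label $z|_U$ for every $U$. The value $w_{z|_U}(j,M,h)$ depends only on $h$ and the product $Mz|_U$. That product is determined by $z$ and the name of $M$. So there is a sign function $f^z$ on points with $f^z_U=w_{z|_U}$.

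If $z$ satisfies the clauses of $U$, then Lemma 4.2 gives $F_U=e_{z|_U}$, and therefore
$$
\langle F_U,QF_U\rangle=q_1=1. \tag{11}
$$
This proves the second assertion.

For an arbitrary formula, take orthonormal vectors $b_0$ and $b_x$, one for each variable $x$. For a clause $c$ on variables $x_1,x_2,x_3$, consider the four assignments $\sigma\in\mathbb F_2^3$ whose parity differs from that of the falsifying assignment. For these, put
$$
v_{c,\sigma}=\frac14\Big(b_0+\sum_{i=1}^3(-1)^{\sigma_i}b_{x_i}\Big),
$$
and put $v_{c,\sigma}=0$ for the other four.

These vectors are orthogonal, and their squared norms sum to $1$. Their sum is $b_0$. Their sum over $\sigma_i=\theta$ is $\frac12(b_0+(-1)^\theta b_{x_i})$, which does not depend on the clause.

For $\sigma\in\Gamma_U$, let $v_{U,\sigma}$ be the tensor product of these vectors over the $R$ positions. Define
$$
f_U=\sum_{\sigma\in\Sigma_U}w_\sigma\,v_{U,\sigma}.
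$$
This function takes unit vector values. By the two identities for sums, its value depends only on the point, and not otherwise on $U$. Lemma 4.2 gives $F_U=\sum_\sigma e_\sigma v_{U,\sigma}$. So this vector solution has value $\mathbb E_U\sum_\sigma\|v_{U,\sigma}\|^2=1$. ∎

### 5.3 Soundness

Put $p=R^{-2/3}$. Given $U$, form $V$ as follows. Independently in each position, with probability $p$, replace the clause by a uniformly random one of its variables.

Let $\Gamma_V$ be the label space of $V$, with three coordinates for each clause and one for each variable. We identify frequencies in $\Gamma_V$ with frequencies in $\Gamma_U$ that vanish on the deleted coordinates. Labels restrict from $U$ to $V$.

Consider the following two-prover game. One prover receives a uniform $U$ and answers $\sigma\in\Sigma_U$. The other receives $V$ and answers a label in $\Gamma_V$. They win if the second answer is $\sigma|_V$.

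**Lemma 5.3 (Outer game).** *If the formula is far from satisfiable, the provers win with probability at most $\exp(-c_0R^{1/3})$, where $c_0>0$ is absolute.*

*Proof.* The clause-versus-variable game has value at most $1-1/30$. By Raz's theorem [Raz98], its $r$-fold repetition has value at most $(1-c_0)^r$ for an absolute $c_0>0$.

Condition on the set of replaced positions and on the clauses in the other positions. If $r$ positions were replaced, the winning probability is at most $(1-c_0)^r$. Averaging gives $(1-c_0p)^R\le\exp(-c_0R^{1/3})$. ∎

The next lemma is the covering property of [KS13, KMS17].

**Lemma 5.4 (Covering).** *Fix $U$ and $k\le k_L$. Choose $V$ given $U$, and then choose $M$ uniformly from $\Gamma_V^{k+1}$. The total variation distance between the law of $M$ and the uniform law on $\Gamma_U^{k+1}$ is at most*
$$
\zeta=\big(\exp(4^{k_L+1}R^{-1/3})-1\big)^{1/2}.
$$

*Proof.* The positions are independent. In one position, the density with respect to the uniform law is $1+p(\omega-1)$, where $\mathbb E\omega=1$ and $0\le\omega\le4^{k+1}$. Its second moment is at most $1+p^24^{k+1}$.

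The full density thus has second moment at most $\exp(Rp^24^{k+1})$. Apply Cauchy–Schwarz. ∎

Both bounds tend to zero as $R\to\infty$. Fix $R$ so large that
$$
2D\Lambda^2\zeta\le\tau/5,\qquad \exp(-c_0R^{1/3})<\varepsilon\tau/2. \tag{12}
$$

**Lemma 5.5 (Influences are rare).** *Suppose the formula is far from satisfiable, and let $f$ be a sign function on points. Then $F_U$ has an influence greater than $\tau$ for at most an $\varepsilon$ fraction of the questions $U$.*

*Proof.* If the rows of $M$ lie in $\Gamma_V$, then each replaced position has at most one nonzero column. The name of $M$ is then determined by $V$ and $M$. So $f$ induces a function $f_V$ on $\Omega(\Gamma_V)$ that does not depend on $U$.

The second prover answers each label $\sigma'$ with probability at least $\mathrm{Inf}_{\sigma'}(J^*f_V)$. This is possible because these influences sum to at most $1$.

Suppose that $\mathrm{Inf}_\sigma(F_U)>\tau$. Then $\sigma\in\Sigma_U$, and the first prover answers one such $\sigma$. We claim that the provers win with probability at least $\tau/2$, conditional on this $U$.

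Let $\psi$ be the slice of $J^*f_U$ at $\sigma$, and put $\iota=\|\psi\|^2$. Then $\iota>\tau$, and Lemma 4.2 gives $\|\psi\|_\infty\le\Lambda$. Also,
$$
\mathbb E\big[f_U\cdot J(\sigma*\psi)\big]=\iota,
$$
and the integrand is bounded by $D\Lambda^2$.

Let $\psi_V$ be the restriction of $\psi$ to frequencies in $\Gamma_V$. When the rows of $M$ lie in $\Gamma_V$, the integrand equals $f_V\cdot J(\sigma|_V*\psi_V)$. By Lemma 5.4 and (12),
$$
\mathbb E_V\big\langle J^*f_V,\ \sigma|_V*\psi_V\big\rangle\ge\iota-\tau/5\ge\tfrac45\iota .
$$

Next, $\sum_m\psi_m(S_2,\dots,S_m)^2$ is a function of fewer than $D$ rows, and it is bounded by $D\Lambda^2$. The same lemma gives
$$
\mathbb E_V\|\psi_V\|^2\le\iota+\tau/5\le\tfrac65\iota .
$$

By (1) and Cauchy–Schwarz,
$$
\mathbb E_V\,\mathrm{Inf}_{\sigma|_V}(J^*f_V)\ge\frac{(4\iota/5)^2}{6\iota/5}>\frac\tau2 .
$$
This proves the claim.

If more than an $\varepsilon$ fraction of the questions had a large influence, the provers would win with probability at least $\varepsilon\tau/2$. That contradicts Lemma 5.3 and (12). ∎

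*Proof of Theorem 5.1.* By Lemma 5.2, only the last assertion remains. Let $f,g$ be sign functions on points.

By Lemma 5.5, for all but a $2\varepsilon$ fraction of the questions, every influence of both $F_U$ and $G_U$ is at most $\tau$. For such a question, Theorem 4.3 gives $F',G'\in\mathcal K$ within distance $\varepsilon$ of $F_U$ and $G_U$, respectively.

The definition of $v(q)$ gives $\langle F',QG'\rangle\le v(q)$. All four kernels have norm at most $1$, so
$$
\langle F_U,QG_U\rangle\le v(q)+2\varepsilon .
$$
Every other question contributes at most $1$. Hence $B(f,g)\le v(q)+4\varepsilon$. ∎

## 6 A Sum-of-Squares Lower Bound

A *pseudo-expectation of degree $d$* on sign variables is a linear functional $\widetilde{\mathbb E}$ on polynomials of degree at most $d$, taken modulo the relations $x_i^2=1$. It must satisfy $\widetilde{\mathbb E}1=1$, and $\widetilde{\mathbb E}r^2\ge0$ whenever $\deg r\le d/2$. The degree-$d$ relaxation maximizes $\widetilde{\mathbb E}\sum a_{ij}f_ig_j$ over these functionals. For $d\ge2$, its value is at most $\mathrm{SDP}(A)$.

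For a clause $c$, let $p_c$ be the indicator that $c$ is violated, written as a cubic polynomial in sign variables.

**Theorem 6.1 ([Gri01, Sch08]).** *There is $\kappa>0$ with the following property. For every large $n$, some formula with $n$ variables and $\Theta(n)$ clauses is far from satisfiable and has a pseudo-expectation of degree $\kappa n$ such that $\widetilde{\mathbb E}[p_cr]=0$ for every clause $c$ and every $r$ with $\deg r\le\kappa n-3$.*

*Proof of Theorem 1.2.* Apply Theorem 5.1 to these formulas, using a game from Corollary 2.3 and error parameter $\varepsilon/5$ in both results. The matrix has size $N=O(n^R)$, with $N\to\infty$, and $\mathrm{OPT}(A)\le1/K_G+\varepsilon$.

For each point, the value of the function $f^z$ from Lemma 5.2 is a sign depending on at most $3R$ coordinates of $z$. Substituting $f=g=f^z$ therefore turns $\widetilde{\mathbb E}$ into a pseudo-expectation of degree $\lfloor\kappa n/(3R)\rfloor$ on the row and column variables of $A$.

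We have $B(f^z,f^z)=\mathbb E_U\,b_U(z)$, where $b_U(z)=\langle F_U,QF_U\rangle$ depends only on the variables of $U$. By (11), $b_U(z)=1$ whenever $z$ satisfies the clauses of $U$. Hence
$$
1-b_U=(1-b_U)\Big(1-\prod_{c\in U}(1-p_c)\Big).
$$
The right side is a sum of terms $p_cr$ in which $r$ depends on at most $3R$ variables. Thus $\widetilde{\mathbb E}b_U=1$ for large $n$.

The relaxation has value at least $1$, and it has value at most $\mathrm{SDP}(A)=1$. Finally, $\lfloor\kappa n/(3R)\rfloor\ge N^{1/(2R)}$ for large $n$. ∎

## 7 Discussion and Related Work

**Sources of the ideas.** The use of Hermite operators for optimal hardness is due to [RS09]. Enforcing consistency by a linear projection, which exploits the freedom to use negative weights, comes from [GRSW16, BRS17]. Those reductions project the degree-one part, whereas reaching $K_G$ here requires simultaneous control of all degrees up to $D$.

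The partially repeated game and its covering property come from [KS13, KMS17]. Comparing a function with its restrictions under random identifications of labels is also central to [BKM21], where it is used with a conjectured hardness assumption. Choosing a random parameter among widely separated scales goes back to Håstad's test for satisfiable formulas [Hås01]. Lemma 4.4 uses the standard method of Gaussian interpolation. The new ingredients are the map $J$, the comparison in Proposition 4.7, and its use to recover bounded functions by duality.

**Open Challenges.** The exponent of the reduction grows as $\varepsilon$ decreases. It remains open whether beating $K_G$ requires time $2^{N^c}$ for a fixed $c>0$, under a standard hypothesis. Our matrices have entries of both signs, so the argument gives no optimal hardness for Max-Cut. The value of $K_G$ also remains open. Any further lower bound on it transfers to Theorems 1.1 and 1.2, and by [HJM26] both already apply to every factor below $1.773$.

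## Appendix A: Proof of the Invariance Lemma

Let $H_r$ be the orthonormal Hermite polynomial of degree $r$. Expand $I(\eta)$ in products of these polynomials. This writes $I(\eta)$ as a polynomial in the blocks $(H_1(X_y),\dots,H_D(X_y))$, and the polynomial is affine in each block.

Replace the blocks, one at a time, by independent uniform signs $(\epsilon_{y,1},\dots,\epsilon_{y,D})$. Just before and just after replacing block $y$, the polynomial has the forms
$$
W_0+\sum_{r=1}^DW_rH_r(X_y)\qquad\text{and}\qquad W_0+\sum_{r=1}^DW_r\epsilon_{y,r},
$$
where $W_0,\dots,W_D$ are independent of that block.

Conditional on $W_0,\dots,W_D$, the two sums over $r$ have mean zero and equal variance. Each sum is a polynomial of degree at most $D$ in independent Gaussians and signs. Its second moment is the total squared weight of the Fourier coefficients of $\eta$ that involve $y$, which is at most $D\,\mathrm{Inf}_y(\eta)$.

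Expand $\Psi$ to second order around $W_0$ and apply hypercontractivity to the remainder. The replacement changes the expectation of $\Psi$ by at most $C\delta^{-2}\mathrm{Inf}_y(\eta)^{3/2}$.

After all replacements, condition on the signs $(\epsilon_{y,1})_y$. Only the monomials with distinct indices survive, so the conditional expectation of the polynomial is $P(\eta)$ evaluated at those signs. Jensen's inequality for $\Psi$ completes the proof. ∎
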